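# Universal rate and stability of radial blow-up for the fully parabolic Keller–Segel system in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify radial finite-time blow-up for the parabolic–parabolic Keller–Segel system in $\mathbb R^2$, for all masses and all values of the parameters. Every such solution concentrates exactly the mass $8\pi$, in a single ground-state bubble, at the scale
$$\lambda(t)\sim 2e^{\tau-1-\gamma/2}\sqrt{T-t}\;e^{-\sqrt{|\log (T-t)|/2}}.$$
Here $\tau$ is the relaxation time of the chemical and $\gamma$ is Euler's constant. We also find the final profile and prove that every radial blow-up is stable under radial perturbations.

## 1. Introduction

For $\tau>0$ and $\alpha\ge0$ consider
$$u_t=\Delta u-\nabla\cdot(u\nabla v),\qquad \tau v_t=\Delta v-\alpha v+u\qquad\text{in }\mathbb R^2. \tag{1.1}$$
Put $Q=8(1+|x|^2)^{-2}$ and $Q_\lambda=\lambda^{-2}Q(\cdot/\lambda)$.

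Let $X$ be the set of radial pairs with $0\le u_0\in L^1\cap L^\infty$, $u_0\not\equiv0$ and $v_0$ Lipschitz. Distances in $X$ are measured by $\|u_0\|_{L^1\cap L^\infty}+\|\nabla v_0\|_\infty$.

The standard contraction argument for $(u,\nabla v)$ gives a unique maximal solution on $[0,T_{\max})$. It depends continuously on the data, and $T_{\max}$ is lower semicontinuous. For $t>0$ the solution is smooth and $u>0$. The mass $M=\int u$ is conserved. If $T_{\max}<\infty$, then $u$ is unbounded.

### Previous results

For the fully parabolic system, a blow-up rate was known only for specially constructed solutions.

- Herrero and Velázquez [HV] constructed a radial collapsing solution in a disc.
- Schweyer [S] treated (1.1) with $\tau=1$, $\alpha=0$ (his $v$ has the opposite sign). He constructed an open set of radial data near the ground state, with mass slightly above $8\pi$, for which $u\approx Q_{\lambda(t)}$ and $\lambda(t)=\sqrt{T-t}\,e^{-\sqrt{|\log(T-t)|/2}+O(1)}$.
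- For general radial blow-up in a disc, Nagai, Senba and Suzuki [NSS] showed that a Dirac mass of weight at least $8\pi$ forms.
- Mizoguchi gave criteria for finite-time blow-up [M2] and showed that blow-up is of type II [M1].

Whether the weight equals $8\pi$ is listed as open in [So]. Heihoff and Winkler [HW] describe it as widely open to what extent the mechanism of [HV, S] is typical. Without symmetry, they prove a logarithmic lower bound on the local entropy along a sequence of times. Both papers work in bounded domains.

For the parabolic–elliptic system ($\tau=\alpha=0$) more is known. Stable blow-up was constructed in [RS], and the constant $2e^{-1-\gamma/2}$ and nonradial stability were obtained in [CGMN]. Mizoguchi [M3] proved that this rate is universal among radial solutions; see also [BC]. That classification uses comparison arguments for a single scalar equation, a reduction that is lost when $\tau>0$.

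### New results

**Theorem 1.** Let $\tau>0$, $\alpha\ge0$ and $(u_0,v_0)\in X$. Suppose that $T=T_{\max}<\infty$, and put $\lambda(t)=(8/u(0,t))^{1/2}$. Then, as $t\uparrow T$:

1. $u(t)\overset{*}{\rightharpoonup}8\pi\delta_0+u_*$ for some $u_*\in L^1$.
2. $\lambda^2u(\lambda y,t)\to Q(y)$ and $\lambda(\nabla v)(\lambda y,t)\to\nabla\log Q(y)$, uniformly on $\mathbb R^2$ and in $C^\infty_{\rm loc}$.
3. With $s=|\log(T-t)|$,
$$\lambda(t)=2e^{\tau-1-\gamma/2}\,\sqrt{T-t}\;e^{-\sqrt{s/2}}\Big(1+O\Big(\frac{\log s}{\sqrt s}\Big)\Big).$$
4. The final profile satisfies $u_*(x)\sim 8e^{2\tau-2-\gamma}\,|x|^{-2}e^{-2\sqrt{|\log|x||}}$ as $x\to0$.

**Theorem 2.** Let $\tau>0$ and $\alpha\ge0$.

1. The set of data with $T_{\max}<\infty$ is open in $X$, and $T_{\max}$ is continuous on it.
2. For every $\mu>1$ this set contains $(\mu Q_{\lambda_0},\mu\log Q_{\lambda_0})$, of mass $8\pi\mu$, for all small $\lambda_0$. If $\alpha=0$, it does so for all $\lambda_0>0$.

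Thus the regime of [S] is the only radial blow-up regime, and it is always stable. No closeness to $Q$ and no restriction on $M,\tau,\alpha$ is needed. The undetermined factor $e^{O(1)}$ becomes an explicit constant, which is $e^\tau$ times the parabolic–elliptic one.

For radial functions $\|\nabla\eta\|_\infty\le C\|\Delta\eta\|_2$, so our class of perturbations contains that of [S]. Part 2 of Theorem 2 is in the spirit of [M2] and is included to make the paper self-contained. Nonradial solutions and bounded domains are not treated.

**Method.** The dissipation of a localized free energy controls the distance to a bubble, with an almost optimal power. Two Gaussian moments then determine the scale. We use several known ideas:

- partial masses [JL] and the free energy [NSY];
- bounding the energy by its dissipation [W, M2];
- backward self-similar variables [GK];
- a slowly varying majorant, in the manner of Tao's frequency envelopes.

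Nonlocal equations for the scale also appear in gluing constructions such as [BDPM].

## 2. Radial variables and regularity

Set $\zeta=|x|^2/4$ and
$$m=\frac1{8\pi}\int_{|y|<|x|}u\,dy,\quad n=-\frac{x\cdot\nabla v}4,\quad w=m-1,\quad z=n-m,\quad p=\zeta m_\zeta=\frac{|x|^2u}8 .$$
Then $m$ is bounded and strictly increasing in $\zeta$, and
$$m_t=\zeta m_{\zeta\zeta}+2nm_\zeta,\qquad \tau n_t=\zeta z_{\zeta\zeta}-\alpha n. \tag{2.1}$$
With $f(y)=y(1-y)$ and $g=p-f(m)=(\zeta w)_\zeta+w^2$, the first equation reads
$$m_t=g_\zeta+2zm_\zeta. \tag{2.2}$$
The pair $(Q_\lambda,\log Q_\lambda)$ has $m=\zeta/(\zeta+\lambda^2/4)$ and $g=z=0$.

**Convention.** In Sections 2–4, $T$ is any finite reference time with $T\le T_{\max}$. The number $K\ge1$ bounds $M$, $\|\nabla v_0\|_\infty$, $T$ and $1/T$. Constants depend only on $K,\tau,\alpha$ and on the exponents or orders of differentiation involved. This uniformity is used in Section 7.

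We use two standard facts.

**(P)** Suppose $\nabla v$ is bounded in $L^\infty_tL^4_x$ on a unit parabolic cylinder. Then $u\le C\|u\|_{L^1}$ on smaller cylinders. Interior $L^q$ and Schauder estimates, applied alternately to the equations for $\nabla v$ and $u$, then bound all derivatives of $u$ and $\nabla v$ [LSU].

**(I)** If all derivatives of $\phi$ are bounded on a fixed interval, then $\|\phi\|_{C^j}\le C_{j,\nu}\|\phi\|_{L^2}^{1-\nu}$ for every $\nu\in(0,1)$. In the interior of the interval, $L^2$ may be replaced by a negative Sobolev norm.

We also use Duhamel's formula
$$v(t)=e^{-\alpha t/\tau}e^{t\Delta/\tau}v_0+\int_0^{t/\tau}e^{-\alpha\theta}e^{\theta\Delta}u(t-\tau\theta)\,d\theta. \tag{2.3}$$

**Lemma 2.1.** For $T/2\le t<T$ and $0<\zeta\le1$,
$$|(\zeta\partial_\zeta)^i(\zeta\partial_t)^j(m,n)|\le C_{ij}.$$
For these times and $\zeta\ge1$, the functions $u$, $\nabla v$ and all their derivatives are bounded.

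*Proof.* Fix $x_0\neq0$. Let $R=\frac14\min(|x_0|,\sqrt T)$ and let $\mathcal B$ be the ball of radius $2R$ about $x_0$. Since $u$ is radial, we may average the heat kernel over rotations. This gives
$$|\nabla e^{\theta\Delta}u|\le C\min(\theta^{-3/2},R^{-1}\theta^{-1})\quad\text{on }\mathcal B .$$
Also $\|\nabla e^{\theta\Delta}u\|_1\le C\theta^{-1/2}$. Hence
$$\|\nabla e^{\theta\Delta}u\|_{L^4(\mathcal B)}\le C\min(R^{1/2}\theta^{-3/2},\,R^{-3/4}\theta^{-7/8}).$$
By (2.3), $\|\nabla v(t)\|_{L^4(\mathcal B)}\le CR^{-1/2}$ for all $t<T$. This bound and the mass are scale invariant. Rescale by $R$ and apply (P). ∎

**Lemma 2.2.** Let $h\le1$ and $T/2+h\le t_1<T$. Suppose $n\le1/8$ on $(0,h]\times[t_1-h,t_1]$. Then at time $t_1$, for $\zeta\le h/8$,
$$h^{1+j/2}|\nabla^ju|+h^{(j+1)/2}|\nabla^{j+1}v|\le C_j .$$

*Proof.* Rescale to $h=1$ and to the time interval $[0,1]$. We have $m_t\le\zeta m_{\zeta\zeta}+\frac14m_\zeta$. The function $\int_0^{\zeta/t}y^{-1/4}e^{-y}dy$ solves the corresponding equation. By comparison, $m\le C\zeta^{3/4}$ for $t\ge1/2$.

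The coefficients of the linear equation (2.1) for $m$ are controlled by Lemma 2.1. Interior estimates at scale $\zeta$ give $u=2m_\zeta\le C|x|^{-1/2}$ for $\zeta\le1/2$ and $t\ge3/4$. So $u$ is locally bounded in $L^\infty_tL^3_x$.

Next, $|\nabla v|\le C/|x|$ is locally integrable, and $\|\nabla e^{\theta\Delta}\|_{L^3\to L^\infty}\le C\theta^{-5/6}$. Write $\nabla v$ as the Duhamel term of a cut-off of $u$ plus a local solution of the homogeneous equation. Both parts are locally bounded. Now apply (P). ∎

**Lemma 2.3.** For $0\le\mu\le K$, $0<h\le1/2$ and $T/2\le t<T$, put
$$\mathcal N=h|\log h|+\int_0^{t/\tau}\frac h{(h+\theta)^3}\int_0^\infty|m(\zeta,t-\tau\theta)-\mu|\,e^{-c\zeta/(h+\theta)}d\zeta\,d\theta,$$
where $c>0$ is a small absolute constant. Then for every $\nu\in(0,1)$,
$$|n(h,t)-\mu|+h|n_\zeta(h,t)|\le C_\nu\mathcal N^{1-\nu}.$$

*Proof.* Take $\varphi\in C_c^\infty(\frac12,2)$ and set $\chi=-\int_\zeta^\infty\varphi(y/h)\,dy/y$. Since $dx=4\pi\,d\zeta$ and $\Delta=\partial_\zeta\zeta\partial_\zeta$,
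$$\int v\,\Delta\chi\,dx=8\pi\int n\,\varphi(\zeta/h)\frac{d\zeta}\zeta .$$
Insert (2.3) and split $u=8\pi\mu\delta_0+(u-8\pi\mu\delta_0)$.

The term containing $v_0$ is radial with bounded Hessian, so it contributes $O(h)$ to $n$. The Dirac mass contributes
$$\mu\int_0^{t/\tau}e^{-\alpha\theta}\zeta\theta^{-2}e^{-\zeta/\theta}d\theta=\mu+O(h|\log h|).$$
For the remaining term, let $\psi=e^{\theta\Delta}\Delta\chi$. Then
$$\int(u-8\pi\mu\delta_0)\psi=-8\pi\int(m-\mu)\psi_\zeta\,d\zeta,\qquad |\psi_\zeta|\le2|\nabla^2\psi|\le \frac{C\|\varphi\|_{C^3}\,h}{(h+\theta)^{3}}e^{-c\zeta/(h+\theta)}.$$
Thus $|\int(n-\mu)\varphi(\zeta/h)\,d\zeta/\zeta|\le C\mathcal N\|\varphi\|_{C^3}$. Conclude by Lemma 2.1 and (I). ∎

## 3. Local energy and mass quantization

Let $\sigma=T-t=e^{-s}$ and $\xi=\zeta/\sigma$, for $s\ge s_0:=\log(2K)$. We keep the same names for functions of $(\xi,s)$, and write $dm=m_\xi\,d\xi$. The equations become
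$$q:=m_s+\xi m_\xi=\xi m_{\xi\xi}+2nm_\xi=g_\xi+2zm_\xi,\qquad \tau(n_s+\xi n_\xi)=\xi z_{\xi\xi}-\alpha\sigma n. \tag{3.1}$$

Define
$$J=\int_0^\infty we^{-\xi}d\xi,\quad B=\int_0^\infty w\,\xi e^{-\xi}d\xi,\quad I=B-J=\int_0^\infty\xi e^{-\xi}dm>0,\quad \delta=I+|J| .$$
With $\rho=\min(1,\frac1{4\tau})$, define the local energy and dissipation
$$F=2+\int_0^\rho(p\log p-g+z^2)\frac{d\xi}\xi,\qquad D=\int_0^\rho\Big(\frac{q^2}p+\frac{z_\xi^2}\tau\Big)d\xi .$$

Both $z$ and $g$ vanish at $\xi=0$, and $g_\xi=q-2zm_\xi$. By Cauchy–Schwarz, for $\xi\le\rho$,
$$z^2\le\tau D\xi,\qquad g^2\le CD\int_0^\xi p\,d\xi'\le CD\min(\xi,I). \tag{3.2}$$

A direct computation from (2.1) gives
$$\partial_t\frac{p\log p-g+z^2}\zeta=\partial_\zeta\Big(m_t\log p+\frac2\tau zz_\zeta\Big)-\frac{m_t^2}p-\frac2\tau z_\zeta^2-\frac{2\alpha}\tau\frac{nz}\zeta .$$
Integrate over $0<\zeta<\rho\sigma$ and multiply by $\sigma$. Since $-nz\le m|z|$, the last term contributes at most
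$$C\sigma\|z_\xi\|_{L^2(0,\rho)}\le\tau^{-1}\|z_\xi\|_{L^2(0,\rho)}^2+C\sigma^2 .$$
Therefore
$$F_s\le-D+E,\qquad E=C\big(|q\log p|+|p\log p|+|g|+z^2+|zz_\xi|\big)\big|_{\xi=\rho}+C\sigma^2. \tag{3.3}$$

Because $p\ge0$, Taylor's formula gives $p_\xi(\rho)^2\le Cp(\rho)\|p\|_{C^2(\rho/2,2\rho)}$. Since $q=p_\xi+(2n-1)p/\xi$, it follows that
$$|q(\rho)|^2\le Cp(\rho)\|p\|_{C^2(\rho/2,2\rho)}. \tag{3.4}$$
In particular $E\le C$, by Lemma 2.1.

**Lemma 3.1.** Let $s\ge s_0$ and $0<\epsilon\le C$.

- (a) If $|w(\rho,s)|\le\epsilon$, then $F(s)\ge-C\epsilon\log(2+1/\epsilon)$.
- (b) If also $I(s)\le\epsilon$, then $F(s)\le\frac12D(s)+C\epsilon\log^2(2+1/\epsilon)$.
- (c) $F(s_0+1)\le C$.

*Proof.* Let $\Lambda(y)=2+\int_0^y\log|f|$. Then $\Lambda(1)=0$, so $|w(\rho)|\le\epsilon$ implies $|\Lambda(m(\rho))|\le C\epsilon\log(2+1/\epsilon)$. Since $p\,d\xi/\xi=dm$,
$$F=\Lambda(m(\rho))+\int_0^\rho\Big(p\log\frac p{|f(m)|}-g+z^2\Big)\frac{d\xi}\xi. \tag{3.5}$$

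(a) By Lemma 2.1, $|w(\rho,\cdot)|\le C\epsilon$ on $[s,s+\epsilon]$. The inequality $p\log(p/|f|)\ge p-|f|$ shows that the bracket in (3.5) is at least $f(m)-|f(m)|$. This vanishes where $m\le1$. Where $m>1$ we have $|f(m)|=g-p\le g$, so $|f(m)|\le C\min(\epsilon,\sqrt{D\xi})$. Hence, on $[s,s+\epsilon]$,
$$-F\le C_1\epsilon\log\Big(2+\frac{1+D}\epsilon\Big).$$
By (3.3), the function $y=-F/(C_1\epsilon)$ satisfies $C_1y_s\ge e^y-C/\epsilon$.

Suppose $e^{y(s)}\ge C_2/\epsilon$ with $C_2$ large. Then $y_s\ge e^y/(2C_1)$ from time $s$ on, so $y$ becomes infinite within time $2C_1e^{-y(s)}<\epsilon$. This is impossible, because the solution is smooth for every finite $s$. This proves (a).

(b) By (3.2), $\int_0^\rho z^2\,d\xi/\xi\le\tau\rho D\le D/4$ and
$$\int_0^\rho|g|\,\frac{d\xi}\xi\le C\sqrt{D\epsilon}\,\log(2+1/\epsilon).$$
With $\Gamma=\epsilon+C\sqrt{D\epsilon}\ge\sup_{(0,\rho)}|g|$, we also have
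$$\int_0^\rho\log\frac p{|f(m)|}\,dm\le\int_0^{m(\rho)}\log\Big(1+\frac\Gamma{|f(y)|}\Big)dy\le C\Gamma\log(2+1/\epsilon).$$
Now use (3.5) and Young's inequality.

(c) We have $p\le C$ and $|g|+|z|\le C\min(1,\sqrt{D\xi})$. The definition of $F$ gives $F\le C\log(2+D)$. So $F_s\le C-e^{F/C}$, which implies (c). ∎

**Proposition 3.2.** If $T=T_{\max}$, then part 1 of Theorem 1 holds, and $\delta(s)\to0$.

*Proof.* By Lemma 2.1, $u(t)$ converges smoothly away from the origin to some $u_*\in L^1$. Hence $u(t)\overset*\rightharpoonup8\pi\mu\delta_0+u_*$, where $\mu=m(0+,T)$.

As $h\to0$, the functions $(m,n)(h\zeta,T+ht)$ converge along subsequences in $C^\infty_{\rm loc}(\{\zeta>0,\ t\le0\})$. Any limit $\bar m$ satisfies $\bar m(\cdot,0)\equiv\mu$. The function $\bar m_\zeta\ge0$ solves a linear parabolic equation and vanishes at $t=0$. By the strong maximum principle it vanishes for all $t\le0$, and (2.1) then gives $\bar m\equiv\mu$.

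Consequently $m(\cdot,s)\to\mu$ in $C^\infty_{\rm loc}(0,\infty)$. This gives
$$I\to0,\qquad J\to\mu-1,\qquad g(\rho,s)\to-f(\mu).$$

Lemma 3.1(a) gives $F\ge-C$, and (3.3) gives $F_s\le-D+C$. So $D$ is bounded along some sequence $s_j\to\infty$. By (3.2), $g(\rho,s_j)\to0$. Therefore $\mu\in\{0,1\}$.

Suppose $\mu=0$. By monotonicity in $\zeta$, $m(\zeta,t)\to0$ as $(\zeta,t)\to(0,T)$. Lemma 2.3 and dominated convergence give the same for $n$. Lemmas 2.2 and 2.1 then bound $u$ up to time $T$, a contradiction. So $\mu=1$. ∎

## 4. Quantitative estimates

Again $T\le T_{\max}$ is arbitrary. Put
$$\omega(s)=\max\Big\{e^{s_0-s},\ \sup_{s_0\le s'\le s}e^{s'-s}\delta(s')\Big\}.$$
Then $\max(\sigma,\delta)\le\omega\le C$, and $e^s\omega$ is nondecreasing. We write $O(\omega^{a-})$ for a quantity bounded by $C_\nu\,\omega^{a-\nu}$ for every $\nu>0$.

Define the scale parameter
$$b(s)=\int_0^\infty G(m)\,d\xi,\qquad G(y)=c_0(1-2y)_+^2,$$
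where $c_0$ is fixed by $\int_0^1G(\frac x{1+x})dx=1$. Set
$$U_b=\frac\xi{\xi+b},\qquad \varepsilon=m-U_b=w+\frac b{\xi+b}.$$

Finally, let $A(t,h)=\int_0^\infty w(\zeta,t)e^{-\zeta/h}d\zeta$. Then $J=A(t,\sigma)/\sigma$ and $B=A_h(t,\sigma)$. Integrating (2.2) by parts gives the exact identity
$$(\partial_t-\partial_h)A=\frac1h\int_0^\infty w^2e^{-\zeta/h}d\zeta+2\int_0^\infty ze^{-\zeta/h}dm. \tag{4.1}$$

**Proposition 4.1.** For all $s\ge s_0$,
$$\int_0^\infty|w|e^{-\xi}d\xi\le2\delta,\qquad |w|+|z|=O(\omega^{1-})\,\xi\quad\text{for }\xi\ge\rho. \tag{4.2}$$
There is $\omega_0=\omega_0(K,\tau,\alpha)>0$ such that the following hold whenever $\omega(s)\le\omega_0$.

- (a) For $\xi\le\rho$, $\ \varepsilon=O(\omega^{1-})(\xi+\omega)^{-1/2}$ and $z=O(\omega^{\frac12-})$.
- (b) $0<b\le CI/|\log\omega|$.
- (c) For $\omega^{1/2}\sigma\le h\le\sigma$, $\ (\partial_t-\partial_h)A_h=-\sigma h^{-2}\big(b+O(\omega^{4/3})\big)$. In particular $B_s=-b+O(\omega^{4/3})$.
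- (d) There is a $C^1$ function $Y=J-2\tau b+O(\omega^{4/3})$ such that
$$Y_s=Y+b+\mathcal E,\qquad \int_{s-1}^s|\mathcal E|\le C\omega(s)^{4/3}.$$

*Proof.* **Step 1: the outer region.** Since $w$ is increasing,
$$\int|w-J|e^{-\xi}d\xi\le\iint|w(\xi)-w(\xi')|e^{-\xi-\xi'}d\xi\,d\xi'=2\int(1-e^{-\xi})e^{-\xi}dm\le2I .$$
This is the first bound in (4.2). By monotonicity it gives $|w|\le C\delta$ on each compact subset of $(0,\infty)$.

Fix $0<\eta<\eta'<1$. We claim that
$$|w(\xi,s)|\le C\omega(s)^\eta\xi^{\eta'}\qquad\text{for }\xi\ge\rho/2. \tag{4.3}$$
For $s_0\le s'\le s$, let $\Psi(\xi,s')=(\omega(s)e^{s-s'})^\eta\xi^{\eta'}$. Then
$$\Psi_{s'}+\xi\Psi_\xi-\xi\Psi_{\xi\xi}-2n\Psi_\xi\ge\Big(\eta'-\eta-\frac{2|n|}\xi\Big)\Psi .$$
This is nonnegative for $\xi_1\le\xi\le e^{s'}$, if $\xi_1$ is a large constant. The bound $|w|\le C\Psi$ holds on $[\rho/2,\xi_1]$ by the previous paragraph. It holds for $s'=s_0$ and for $\xi\ge e^{s'}$, because $\Psi\ge c$ there. Comparison proves (4.3).

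Next apply Lemma 2.3 with $\mu=1$ and $h=\xi\sigma\le1/2$, where $\xi\ge\rho$. At time $t'=t-\tau\theta$ we have $\sigma\le\sigma':=T-t'\le C(h+\theta)$ and $\omega(s')\le\omega\sigma'/\sigma$. Therefore
$$|w(\zeta,t')|\le C\omega^\eta(\zeta/\sigma)^{\eta'}\ \text{ for }\zeta\ge\sigma',\qquad \int_0^{\sigma'}|w(\zeta,t')|\,d\zeta\le C\sigma'\omega^\eta(\sigma'/\sigma)^{\eta'} .$$
Both bounds are trivial if $s'<s_0$.

The inner integral in $\mathcal N$ is thus at most $C\omega^\eta\sigma^{-\eta'}(h+\theta)^{1+\eta'}$, and so $\mathcal N\le C\omega^\eta\xi^{\eta'}$. For $\xi\sigma\ge1/2$, Lemma 2.1 gives $|z|\le C\xi\sigma\le C\omega\xi$ directly. Since $\eta<1$ is arbitrary, (4.2) follows.

By Lemma 2.3 and (I), $z_\xi(\rho)$ and $\|p\|_{C^2(\rho/2,2\rho)}$ are also $O(\omega^{1-})$. With (3.4) we get $E=O(\omega^{1-})$.

**Step 2: the dissipation.** Apply Lemma 3.1 with $\epsilon=C\omega$. Part (b) and (3.3) give $F_s\le-2F+O(\omega^{1-})$. Integrate from $s_0+1$, using part (c) and $\omega(s')\le e^{s-s'}\omega(s)$. Together with part (a), this gives $F=O(\omega^{1-})$ for $s\ge s_0+1$. Hence, by (3.3),
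$$\int_{s-1}^sD=O(\omega(s)^{1-})\qquad\text{for }s\ge s_0+2. \tag{4.4}$$
From now on $\omega(s)$ is small. This forces $s\ge s_0+3$, and $\omega$ is then small on $[s-1,s]$ as well.

**Step 3: pointwise bounds for $g$ and $z$.** Fix $\xi\le\rho$. Consider $z(\xi,s-\xi\theta)$ and $g(\xi,s-\xi\theta)$ as functions of $\theta\in[0,1]$. All their derivatives are bounded by Lemma 2.1, because $\xi\partial_s=\zeta\partial_t-\xi\zeta\partial_\zeta$.

By (3.2) and (4.4), their squared $L^2(0,1)$ norms are $O(\omega^{1-})$ and $O(\omega^{1-})\min(1,\omega/\xi)$ respectively. Then (I) gives
$$z=O(\omega^{\frac12-}),\qquad g=O(\omega^{1-})(\xi+\omega)^{-1/2}. \tag{4.5}$$

**Step 4: the bubble.** Let $\hat b<\rho$ be the point where $m=1/2$. By (4.2), $\hat b\le C\omega$. The function $\hat\varepsilon=m-U_{\hat b}$ solves
$$\xi\hat\varepsilon_\xi=(1-m-U_{\hat b})\hat\varepsilon+g,\qquad\hat\varepsilon(\hat b)=0 .$$
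The coefficient is at most $\frac12-U_{\hat b}$ for $\xi\ge\hat b$, and at least $\frac12-U_{\hat b}$ for $\xi\le\hat b$. Hence
$$|\hat\varepsilon(\xi)|\le2\,\Big|\int_{\hat b}^\xi\min\Big(\frac\xi y,\frac y\xi\Big)^{1/2}|g(y)|\frac{dy}y\Big|=O(\omega^{1-})(\xi+\omega)^{-1/2}.$$
The definition of $b$ now gives $b=\hat b\,(1+O(\omega^{\frac12-}))$. So $b\le C\omega$ and $U_b-U_{\hat b}=O(\omega^{\frac12-})\,\omega/(\xi+\omega)$. This proves (a).

For (b), take $r=\omega^{-1/4}$. Then $rb\le\rho$, and
$$eI\ge\int_0^{rb}\xi\,dm=\int_0^{rb}\big(m(rb)-m(\xi)\big)d\xi\ge b(\log r-C).$$

Finally, (3.1) gives $b_s-b=\int G'(m)\,q\,d\xi$. The integrand is supported in $(0,\hat b)$, so
$$|b_s-b|\le C\sqrt{bD}. \tag{4.6}$$

**Step 5: proof of (c).** Let $\chi(x)$ be $e^{-x}$ or $(1-x)e^{-x}$, and let $\omega^{1/2}\le\vartheta\le1$. We claim that
$$\int_0^\infty w^2\chi(\xi/\vartheta)\,d\xi=b+O(\omega^{\frac32-}),\qquad\int_0^\infty|z|\,\xi e^{-\xi}dm=O(\omega^{\frac32-}). \tag{4.7}$$
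The region $\xi\ge\rho$ contributes $O(\omega^{2-})$ to both integrals, by (4.2) and an integration by parts in the second one.

On $(0,\rho)$, expand $w^2=(\varepsilon-\frac b{\xi+b})^2$. The term $b^2/(\xi+b)^2$ contributes $b+O(b^2|\log b|/\vartheta)$. By (a), the cross term contributes $b|\log b|\,O(\omega^{\frac12-})$, and $\varepsilon^2$ contributes $O(\omega^{2-})$. The second integral over $(0,\rho)$ is at most $I\sup_{(0,\rho)}|z|$. This proves (4.7).

Differentiating (4.1) in $h$, at $h=\vartheta\sigma$, gives
$$(\partial_t-\partial_h)A_h=\frac\sigma{h^2}\Big(-\int w^2\Big(1-\frac\xi\vartheta\Big)e^{-\xi/\vartheta}d\xi+2\int z\,\xi e^{-\xi/\vartheta}dm\Big).$$
So (c) follows from (4.7).

**Step 6: proof of (d).** We have $|e^{-\xi}-\mathbf 1_{\xi<\rho}|\le C\xi e^{-\xi}$. Therefore (4.1) and (4.7) give
$$J_s=J+b+2\int_0^\rho z\,dm+O(\omega^{\frac32-}). \tag{4.8}$$
In this step, $\simeq$ means equality up to $O(\omega^{1-})\sqrt D+O(\omega^{\frac32-})$.

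Put $x=\xi/b$ and $k(x)=\log(1+x)/x$. Note that
$$\int_0^\rho\big(|k|+|xk'|\big)d\xi\le Cb\log^2b=O(\omega^{1-}). \tag{4.9}$$
Integrate by parts twice, using $\|\varepsilon\|_{L^2(0,\rho)}=O(\omega^{1-})$ and the bounds at $\xi=\rho$ from Step 1. Then use (3.1) and $\sigma\le\omega$. We obtain
$$\int_0^\rho z\,dm\simeq\int_0^\rho z_\xi\frac b{\xi+b}\,d\xi\simeq-\int_0^\rho\xi z_{\xi\xi}\,k\,d\xi\simeq-\tau\int_0^\rho k\,(\partial_s+\xi\partial_\xi)n\,d\xi .$$

Write $n=U_b+\tilde\varepsilon$, where $\tilde\varepsilon=\varepsilon+z=O(\omega^{\frac12-})$. We have $(\partial_s+\xi\partial_\xi)U_b=-(b_s-b)\,\xi/(\xi+b)^2$. So $U_b$ contributes
$$\tau(b_s-b)\int_0^{\rho/b}\frac{\log(1+x)}{(1+x)^2}dx\simeq\tau(b_s-b).$$

For the other part, let $R=\int_0^\rho\tilde\varepsilon k\,d\xi=O(\omega^{\frac32-})$. By (4.6) and (4.9),
$$\int_0^\rho k\,(\partial_s+\xi\partial_\xi)\tilde\varepsilon\,d\xi=R_s-R+\frac{b_s-b}b\int_0^\rho\tilde\varepsilon\,xk'\,d\xi+\rho\,\tilde\varepsilon(\rho)k(\rho/b)\simeq R_s-R .$$
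Thus $\int_0^\rho z\,dm\simeq\tau(\partial_s-1)(b-R)$. Set $Y=J-2\tau(b-R)$. Then (d) follows from (4.8) and (4.4). ∎

## 5. Positivity excludes the fast regimes

In Sections 5 and 6, $T=T_{\max}$, and constants may depend on the solution. By Proposition 3.2, $\omega\to0$. So Proposition 4.1 applies for all large $s$.

**Lemma 5.1.** $I(s)\ge ce^{-6s/5}$ for large $s$.

*Proof.* Let $a=21/10$, $\psi=\xi^a(1-\xi/N)_+^N$ and $\theta=\xi/(N-\xi)$, with $N$ large. By (3.1),
$$\begin{aligned}\frac d{ds}\int\psi\,dm&=\int\big(\xi\psi''+(\xi+1-2n)\psi'\big)dm\\&=\int\Big[-1+(a-2n)\Big(\frac a\xi-1\Big)-2(a+1-n)\theta+(N-1)\theta^2\Big]\psi\,dm .\end{aligned}$$
By Proposition 4.1, $n\le1+o(1)$ on $(0,a]$ and $n\to1$ uniformly on $[a,N]$. So the second term in the bracket is at least $-\frac1{10}-o(1)$. For large $s$, the last two terms have sum at least $-C/(N-1)$, with $C$ independent of $N$.

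Hence the bracket is at least $-6/5$ for a fixed large $N$ and all large $s$. Since $\psi\le C\xi e^{-\xi}$, the lemma follows. ∎

**Lemma 5.2.** As $s\to\infty$, we have $B\sim\delta\sim\omega$, $J=o(B)$ and $B_s=o(B)$.

*Proof.* Let $\kappa(x)=\min(e^{5x/4},e^{-x/2})$ and
$$\Omega(s)=\sup_{s'\ge s_0}\delta(s')\kappa(s'-s).$$
Then $\delta\le\Omega\to0$. Since $\kappa(x+y)\ge\kappa(x)\kappa(y)$,
$$\Omega(s')\kappa(s'-s)\le\Omega(s). \tag{5.1}$$
Lemma 5.1 gives $e^{5s/4}\Omega\to\infty$. Comparing the definitions gives $\omega\le C\Omega^{4/5}$, so $\omega^{4/3}=o(\Omega)$. By Proposition 4.1(b), $b=o(\Omega)$.

Since $Y\to0$, Proposition 4.1(d) gives
$$Y(s)=-\int_0^\infty e^{-x}(b+\mathcal E)(s+x)\,dx. \tag{5.2}$$
By (5.1), $\Omega(s+x)\le e^{x/2}\Omega(s)$ for $x\ge0$. Hence $Y=o(\Omega)$. With Proposition 4.1(c) and $\delta=B-J+|J|$, we obtain
$$J=o(\Omega),\qquad\delta=B+o(\Omega),\qquad B_s=o(\Omega). \tag{5.3}$$

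The supremum defining $\Omega(s)$ is attained at some $s'$. We have $s'\to\infty$ as $s\to\infty$, because $e^{5s/4}\Omega\to\infty$. By (5.1), $\Omega(s')=\delta(s')$. By (5.3), both $B$ and $\delta$ equal $(1+o(1))\delta(s')$ on $[s'-1,s'+1]$.

If $|s'-s|\ge1$, moving $s'$ one unit towards $s$ would multiply $\delta(s')\kappa(s'-s)$ by at least $e^{1/2}-o(1)$. This contradicts maximality. So $|s'-s|<1$, and $B(s)\sim\delta(s)\sim\Omega(s)$.

Now (5.3) gives $J=o(B)$ and $B_s=o(B)$. In particular $e^sB$ eventually increases to infinity, and so $\omega\sim B$. ∎

## 6. End of the proof of Theorem 1

Put $L=\log(1/B)\to\infty$. Proposition 4.1(b),(c) and Lemma 5.2 give $b\le CB/L$ and $|(L^2)_s|\le C$. Hence $L\le C\sqrt s$, and
$$|L(s')-L(s)|\le C\frac{|s'-s|}{L(s)}\le C\qquad\text{for }|s'-s|\le3L(s). \tag{6.1}$$
So $\omega(s')$ is comparable to $B(s)$ throughout this window.

### An integral equation for $b$

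Fix a large $s$. Put $\vartheta_0=B^{1/4}$, $y_*=B^{-2}$ and $s_y=s-\log(1+y)$. Let $\vartheta_0\le\vartheta\le1$ and $0\le y\le y_*$. Then $s_y$ lies in the window (6.1), and $(\vartheta+y)/(1+y)\in[\vartheta_0,1]$. So Proposition 4.1(c) gives
$$\frac d{dy}A_h\big(t-y\sigma,(\vartheta+y)\sigma\big)=\frac{1+y}{(\vartheta+y)^2}\big(b(s_y)+O(B^{4/3})\big).$$

Integrate over $[0,y_*]$ and subtract the same identity for $\vartheta=1$. Since $|A_{hh}|\le C/h$, the two values at $y_*$ differ by $O(B^2)$. Thus
$$B-A_h(t,\vartheta\sigma)=\int_0^{y_*}(1+y)\,b(s_y)\Big[\frac1{(\vartheta+y)^2}-\frac1{(1+y)^2}\Big]dy+O\big(B^{4/3}(L+\vartheta^{-1})\big). \tag{6.2}$$
Integrating in $\vartheta\in[\vartheta_0,1]$ gives
$$B-J+\frac{A(t,\vartheta_0\sigma)}\sigma=\int_0^{y_*}\frac{b(s_y)\,dy}{(\vartheta_0+y)(1+y)}+O(B^{5/4}).$$

Recall that $\int_0^\infty e^{-x}(x+r)^{-1}dx=-\log r-\gamma+O(r|\log r|)$ as $r\to0$. With Proposition 4.1(a) and (4.2), this gives
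$$\frac{A(t,\vartheta_0\sigma)}\sigma=\int_0^\infty\Big(\varepsilon-\frac b{\xi+b}\Big)e^{-\xi/\vartheta_0}d\xi=-b\Big(\log\frac{\vartheta_0}b-\gamma\Big)+O(B^{\frac98-}).$$
By (5.2),
$$J=2\tau b-\int_0^{2L}e^{-x}b(s+x)\,dx+O(B^{4/3}).$$

Set $H(r)=r\big(\log(\vartheta_0/r)-\gamma+2\tau\big)$. Combining the last three displays, we get
$$B=H(b)+\int_0^{y_*}\frac{b(s_y)\,dy}{(\vartheta_0+y)(1+y)}-\int_0^{2L}e^{-x}b(s+x)\,dx+O(B^{10/9}). \tag{6.3}$$

### Solving the equation

Let $c_*=2\tau-1-\gamma$. Define $\beta=e^{-\ell}$, with $\ell$ large, by
$$B=\beta(\ell+c_*).$$
Then $\ell=L+\log L+o(1)$, and $b\le C\beta$. By (6.1), $|\beta(s')/\beta(s)-1|\le C|s'-s|/L$ in the window. Therefore
$$\int_0^{y_*}\frac{\beta(s_y)\,dy}{(\vartheta_0+y)(1+y)}=\beta\Big(\frac L4+O(L^{-1})\Big),\qquad\int_0^{2L}e^{-x}\beta(s+x)\,dx=\beta\big(1+O(L^{-1})\big).$$
So (6.3) also holds with $\beta$ in place of $b$, with error $O(\beta/L)$.

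Subtract the two equations. For large $s$ we have $H'\ge\frac34L$ on $(0,C\beta]$. Hence the bounded function $Z=|b/\beta-1|$ satisfies
$$Z(s)\le\frac12\sup_{|s'-s|\le3L(s)}Z(s')+\frac C{L(s)^2}. \tag{6.4}$$
Taking the upper limit gives $Z\to0$.

Now $B_s=-\beta\ell_s(\ell+c_*-1)$, so Proposition 4.1(c) becomes
$$\ell_s\,(\ell+c_*-1)=1+O(Z)+O(B^{1/4}). \tag{6.5}$$
Thus $L\sim\ell\sim\sqrt{2s}$. We may then iterate (6.4) $\lceil\log_2s\rceil$ times without leaving $[s/2,2s]$. This gives $Z=O(1/s)$.

Integrating (6.5) again gives $(\ell+c_*-1)^2=2s+O(\log s)$. Therefore
$$b(s)=e^{2\tau-2-\gamma}\,e^{-\sqrt{2s}}\Big(1+O\Big(\frac{\log s}{\sqrt s}\Big)\Big). \tag{6.6}$$

### Parts 2 and 3

Let $\lambda_1^2=4\sigma b$. By Proposition 4.1(a), both $m(by,s)$ and $n(by,s)$ equal $\frac y{1+y}+O(B^{1/3})$ for $by\le\rho$.

Take $h=\sigma b/10$. By (6.6), $\sigma b$ changes by a factor $1+o(1)$ on $[t-h,t]$. So $n\le\frac1{11}+o(1)$ on $(0,h]\times[t-h,t]$, and Lemma 2.2 applies.

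Together with Lemma 2.1, this bounds all derivatives of $\lambda_1^2u(\lambda_1\cdot,t)$ and $\lambda_1(\nabla v)(\lambda_1\cdot,t)$ locally. These functions therefore converge in $C^\infty_{\rm loc}$ to $Q$ and $\nabla\log Q$. The convergence is uniform on $\mathbb R^2$, because $u\le C(1+|x|^{-2})$ and $|\nabla v|\le C(1+|x|^{-1})$.

Interpolating between the $O(B^{1/3})$ bound and the bound on second derivatives gives
$$\lambda_1^2/\lambda^2=\partial_y\,m(by,s)\big|_{y=0}=1+O(B^{1/6}).$$
This and (6.6) prove parts 2 and 3.

### Part 4

Fix $\vartheta\in(0,1)$. By (6.2), (6.6) and dominated convergence,
$$\frac{B-A_h(t,\vartheta\sigma)}b\to\frac1\vartheta-1-\log\vartheta .$$
The left side equals $\int_\vartheta^1\theta^{-3}\mathcal L_s(\theta)\,d\theta$, where $\mathcal L_s(\theta)=b^{-1}\int\xi^2e^{-\xi/\theta}dm$ is increasing in $\theta$. Hence $\mathcal L_s(\theta)\to\theta+\theta^2$ on $(0,1)$. By the continuity theorem for Laplace transforms, $p/b\to1+1/\xi$ vaguely on $(0,\infty)$.

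By (2.1), $p$ solves the linear equation
$$p_t=\zeta p_{\zeta\zeta}+(2n-1)p_\zeta+(2\zeta n_\zeta-2n+1)\,p/\zeta,$$
whose coefficients are controlled by Lemma 2.1. Let $P_h(\zeta,t)=p(h\zeta,T+ht)/b(|\log h|)$. By (6.6) and interior estimates, $P_h\to1+|t|/\zeta$ locally uniformly in $\{\zeta>0,\ t<0\}$ as $h\to0$.

It remains to reach $t=0$. For a large constant $\xi_1$ and a small $c>0$, the function
$$\Psi=(\zeta^{1/2}+\zeta^{-1/2})\,e^{\xi_1t/\zeta}$$
is a supersolution of the rescaled equation on $\{\xi_1|t|\le\zeta\le c/h,\ t<0\}$. Indeed $\Psi_t=\xi_1\Psi/\zeta$, while the other terms are $O(\Psi/\zeta)$ there, uniformly in $\xi_1$.

On the boundary $\zeta=\xi_1|t|$, the bound $p(\xi_1,s)\le Cb(s)$ and (6.6) give $P_h\le C(|t|^{1/2}+|t|^{-1/2})$. On the boundary $\zeta=c/h$, we have $P_h\le C/b(|\log h|)\le Ch^{-1/2}$. By comparison, $P_h\le C\Psi$.

Interior estimates now make the $P_h$ equicontinuous near $\zeta=1$ up to $t=0$. So $P_h(1,0)\to1$. This says that $|x|^2u_*(x)/8\sim b(\log(4/|x|^2))$, and part 4 follows from (6.6). ∎

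## 7. Proof of Theorem 2

### Part 1: stability

Let $(u,v)$ blow up at time $T$. Since $T_{\max}$ is lower semicontinuous, it suffices to prove that, for every small $h>0$, all sufficiently close data have $T_{\max}<T+h$.

Choose $K$ valid for all nearby data and all reference times in $[T,T+1]$. Put $t_1=T-h$, and let $\epsilon$ be the value of $B$ at time $t_1$. Then $\epsilon\to0$ as $h\to0$. A tilde denotes a quantity computed with the reference time $T+h$. For our solution these quantities are defined for $t\le t_1$.

For such $t$ we have $\sigma\le\tilde\sigma\le2\sigma$. By (4.2),
$$\tilde\delta\le C\int|w|(1+\xi)e^{-\xi/2}d\xi=O(\omega^{1-}).$$
Since $e^s\omega$ is nondecreasing and $\omega\sim B$, this gives $\tilde\omega\le C\epsilon^{0.95}$ at time $t_1$.

Next, $A_h=\int w(hx,t)\,xe^{-x}dx$ increases with $h$, so $A$ is convex in $h$. At time $t_1$ we therefore have
$$\tilde J=\frac{A(t_1,2h)}{2h}\ge\frac{J+B}2=\Big(\frac12+o(1)\Big)\epsilon,\qquad\tilde b=\frac b2=o(\epsilon).$$
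For small $h$ we conclude that
$$\tilde\omega<\epsilon^{0.9},\qquad\tilde J-2\tau\tilde b>\epsilon/3\qquad\text{at time }t_1. \tag{7.1}$$
These strict inequalities persist for all nearby data, because $m$ depends continuously on the data, uniformly on $[0,\infty)\times[0,t_1]$.

Suppose that one of these nearby solutions has $T_{\max}\ge T+h$. Proposition 4.1 applies to it with reference time $T+h$, and with constants independent of $h$. Drop the tildes, and let $s_1$ correspond to $t_1$. Let $[s_1,s_2]$ be the largest initial subinterval of $[s_1,s_1+\log(1/\epsilon)]$ on which $\omega\le3\epsilon^{0.9}$.

On this interval $\omega^{4/3}\le C\epsilon^{1.2}$. Since $b>0$, Proposition 4.1(d) and (7.1) give $Y(s)\ge\frac14\epsilon e^{s-s_1}$. Hence
$$J(s)\ge\tfrac15\,\epsilon\,e^{s-s_1}>0. \tag{7.2}$$
So $\delta=I+J=B$, and Proposition 4.1(c) gives
$$\delta(s)\le B(s_1)+C\epsilon^{1.2}\log(1/\epsilon)\le2\epsilon^{0.9}.$$
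Thus $\omega\le2\epsilon^{0.9}$ on $[s_1,s_2]$, which forces $s_2=s_1+\log(1/\epsilon)$. But then (7.2) gives $J(s_2)\ge1/5$, contradicting $J\le\omega\le2\epsilon^{0.9}$. This proves part 1.

### Part 2: existence

Fix $\mu>1$ and let $\lambda_0\le1$. Suppose the solution with data $(\mu Q_{\lambda_0},\mu\log Q_{\lambda_0})$ has $T_{\max}\ge1$. Use the reference time $T=1$, so that $t=0$ corresponds to $s=0$.

We have $|\nabla v_0|\le4\mu/|x|$, and hence $|e^{\theta\Delta}\nabla v_0|\le C/|x|$. Also $(u_0,\nabla v_0)$ is bounded in $C^\infty_{\rm loc}(\mathbb R^2\setminus\{0\})$, uniformly in $\lambda_0$. Repeat the proof of Lemma 2.1, with local estimates up to the initial time. It bounds $m$, $n$ and their derivatives on $\rho/2\le\xi\le2\rho$, $0\le s\le\mu$, uniformly in $\lambda_0$.

These bounds and $0\le m\le\mu$ are all that was used in (3.2)–(3.4) and in Lemma 3.1(a). That lemma, with $\epsilon=\mu$, gives $F(0)\ge-C$ independently of $\lambda_0$.

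At $s=0$, however, $z=0$, $p\le\mu/4$ and $m=\mu\xi/(\xi+\lambda_0^2/4)$. Since $f(\mu)<0$,
$$F(0)\le C+\int_0^{4\rho/\lambda_0^2}f\Big(\frac{\mu x}{1+x}\Big)\frac{dx}x\longrightarrow-\infty\qquad\text{as }\lambda_0\to0 .$$
So $T_{\max}<1$ for all small $\lambda_0$. If $\alpha=0$, scaling gives blow-up for every $\lambda_0>0$. ∎
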